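\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}
\newcommand{\LL}{\mathbb L}\newcommand{\La}{\Lambda}
\newcommand{\cS}{\mathcal S}\newcommand{\cZ}{\mathcal Z}\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}\newcommand{\cW}{\mathcal W}\newcommand{\fe}{\mathfrak e}
\newcommand{\x}{\mathbf x}\newcommand{\pr}{\mathrm{pr}}\newcommand{\vir}{\mathrm{vir}}
\newcommand{\reg}{\mathrm{reg}}\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\diag}{diag}
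\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}

\title[The full Fourier expansion of the central derivative]{Arithmetic special cycles and the full Fourier expansion of the central derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

We prove that the central derivative of the incoherent Siegel Eisenstein series of genus $n+1$ attached to an even lattice of signature $(n,2)$ is the generating series for the arithmetic degrees of special cycles. All Fourier coefficients are included, singular or not, and no prime is inverted.

For $n=2$ the cycles are the arithmetic Hirzebruch--Zagier cycles on (twisted) Hilbert--Blumenthal surfaces introduced by Kudla and Rapoport. Their main theorem \cite[Theorems 3 and 12.3]{KR} treats those positive definite indices $T$ for which the cycle is a finite scheme over an odd prime of good reduction. In Remark 12.4 they ask for an interpretation of the remaining coefficients. For arbitrary $n$, the expected identity is Kudla's arithmetic Siegel--Weil formula \cite[(6.6)]{Ku3}.

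For Shimura curves the formula is due to Kudla, Rapoport and Yang \cite{KRY}. In higher dimension, beginning with Gross and Keating \cite{GK}, most results concern nonsingular $T$. Terstiege \cite{Te} removed the finiteness hypothesis of \cite{KR}. Li and Zhang \cite{LZ} proved the formula for all $n$ and all $T>0$ at odd primes of good reduction; see \cite{XLi} for totally real fields and \cite{HZZ,HZ} for cases of bad reduction. Nonsingular indefinite $T$ were treated by Bruinier and Yang \cite{BY} and by Garcia and Sankaran \cite{GS}. The latter also found the archimedean contribution for singular $T$ on compact varieties. What remains for singular $T$ is a global height. Such heights were computed by Bruinier, Burgos Gil and K\"uhn \cite{BBK} for Hirzebruch--Zagier divisors in prime discriminant, by H\"ormann \cite{Ho} in every dimension but only up to logarithms of bad primes, and by Chen and Zhu \cite{CZ} on the product of two modular curves. Chen \cite{Ch} treats corank one for unitary groups.

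To state our results, let $L$ be an even lattice of signature $(n,2)$ with $n\ge1$, and let $M$ be its GSpin Shimura variety. For $\mu\in(L^\vee/L)^{n+1}$, let $E_\mu(\tau,s)$ be the Eisenstein series of genus $n+1$ and weight $1+n/2$ formed with the standard section of the coset $\mu$. It vanishes at its center $s=0$. Degrees and heights are taken with respect to $\omega^{-1}$, where $\omega$ is the tautological line bundle.

Suppose first that $L$ is maximal. Then $M$ has a flat model over $\Z$, which for $n\ge2$ is the normal model of \cite{AGHMP}. For $T\ge0$ it carries a special cycle $\cZ(T,\mu)$ of virtual codimension $\operatorname{rank}T$. Let $h(T,\mu)$ be the height of this cycle, and put $h(T,\mu)=0$ for other $T$. With $v=\operatorname{Im}\tau$, the arithmetic degree is
\[
\widehat{\deg}\,\widehat\cZ(T,\mu;v)=h(T,\mu)+\tfrac12\,\mathfrak g(T,\mu;v),\tag{I.1}
\]
where $\mathfrak g$ is the integral of a Green form of Garcia--Sankaran type. Section 2 gives the precise definitions, also for lattices which are not maximal.

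\begin{main}
For every even lattice $L$ of signature $(n,2)$, $n\geq 1$, and every $\mu$,
\[
\sum_{T\in\Sym_{n+1}(\Q)}\widehat{\deg}\,\widehat\cZ(T,\mu;v)\,q^T=-\tfrac12\deg(M)\cdot E'_\mu(\tau,0).
\]
In particular, the left side is a non-holomorphic Siegel modular form of weight $1+n/2$.
\end{main}

Take $n=2$. If $T>0$ and the cycle is finite, (I.1) is a sum of lengths times $\log p$, as in \cite{KR}. The semidefinite $T$ of rank $2$, $1$ and $0$ contribute the heights of CM cycles, the heights of Hirzebruch--Zagier divisors, and the arithmetic volume of the surface.

Three features of (I.1) should be pointed out.
\begin{enumerate}
\item We define the degrees directly. We do not construct classes in the arithmetic Chow group of a compactification.
\item If $M$ is not compact, divergent integrals over $M$ are regularized in the sense of Kudla and Rallis.
\item If $L$ is not maximal, we use a virtual fundamental class. It may differ from that of the flat model at the primes where $L$ is not maximal.
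\end{enumerate}
The last two do not arise for a maximal anisotropic lattice, and so not for the twisted Hilbert--Blumenthal surfaces of maximal level.

The main step is an exact height formula in every codimension. Let $\cS$ be the smooth model over $\Z$ attached to an even unimodular lattice of signature $(N,2)$, $N\ge10$. A positive definite even lattice $\La$ defines a special cycle $\cZ(\La)$ on $\cS$, with a height $h(\La)$. Let $a(\La,s)$ be the explicit product (\ref{a}) of local densities, zeta functions and gamma factors.

\begin{main}
If $\operatorname{rank}\La\le N$, then $\deg\cZ(\La)_\Q=a(\La,0)$ and $h(\La)=-a'(\La,0)$. If $\operatorname{rank}\La=N+1$, then $h(\La)=-\frac12a'(\La,0)$.
\end{main}

The degree formula is Siegel's, and the last assertion at odd primes is the theorem of Li and Zhang. Our induction needs the last assertion at $p=2$ as well, so we prove it for all primes at once.

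We show that the errors in Theorem 2, for $\La$ and for the lattices obtained by adjoining one vector to $\La$, are Fourier coefficients of a single holomorphic modular form. The geometric input is the theorem of Howard and Madapusi Pera \cite{HMP} on integral Borcherds products. In top rank we prove that this form vanishes by induction on a valuation. That idea comes from W.~Zhang's proof of the arithmetic fundamental lemma \cite{Zh} and Luo's global proof of the unitary Kudla--Rapoport conjecture \cite{Luo}. Constant terms then carry the result down through the ranks. Induction by Borcherds products goes back to \cite{BBK,Ho}, and auxiliary theta series are used in a related way by Howard and Madapusi \cite{HM}. The archimedean argument follows \cite{GS}.

Section 0 collects facts about lattices. Sections 1 and 2 define the cycles and their degrees, and section 3 treats the Eisenstein series. The modular form just mentioned is constructed in section 4. Theorems 2 and 1 are proved in sections 5 and 6.

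\medskip\noindent\textbf{Table of contents}
\begin{enumerate}
\item[0.] Preliminaries on lattices
\item[1.] Models over $\Z$ and special cycles
\item[2.] Heights and arithmetic degrees
\item[3.] Local densities and Eisenstein series
\item[4.] Borcherds relations on special cycles
\item[5.] The heights of special cycles
\item[6.] The generating series
\end{enumerate}

\medskip\noindent\textbf{Notation.}
We write $(x,y)=Q(x+y)-Q(x)-Q(y)$, and $Q(\x)=\frac12((x_i,x_j))$ for a tuple $\x$. A lattice is even if $Q$ is integral on it, and its determinant is that of $(\ ,\ )$. We write $H$ for the hyperbolic plane, $T[U]={}^tUTU$, and $q^T=e^{2\pi i\tr T\tau}$. A prime on a function denotes $\partial/\partial s$. Chow groups have rational coefficients. Degrees and integrals on stacks are weighted by automorphisms.

\setcounter{section}{-1}
\section{Preliminaries on lattices}

Fix an even unimodular lattice $\LL$ of signature $(N,2)$ with $N\ge10$, and put $k=1+N/2$. Then $N\equiv2\bmod8$, and $\LL\otimes\Z_p\simeq H^k$ for all $p$. The letter $\La$ denotes a positive definite even lattice of rank $r\le N+1$, and we put
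\[
n=n(\La)=N-r,\qquad \kappa=1+n/2 .
\]
Sums over $\La'$ run over the even lattices with $\La\subset\La'\subset\La_\Q$. If $\La_\Q$ embeds in $\LL_\Q$, which is automatic for $n\ge1$, its orthogonal complement is denoted $V_\La$. We call $\La$ \emph{exceptional} if $n=1$ and $V_\La$ is isotropic, or if $n=2$ and $\det V_\La$ is a square.

Let $T\in\Sym_j(\Q)$ be positive semidefinite and let $\mu\in(\La^\vee)^j$, with $T+Q(\mu)$ half-integral. Give $\La\oplus\Z^j$ the form $(\lambda,b)\mapsto Q(\lambda+\mu b)+T[b]$, and let $\La[T,\mu]$ be its quotient by the radical. This is an even lattice containing $\La$, and it depends only on $\mu$ modulo $\La^j$. Put
\[
\iota_\La(T,\mu)=[\La_0:\La],\qquad \La_0=\La+\mu(\ker T\cap\Z^j).
\]
Terms involving $\La[T,\mu]$ are understood to be zero if $(T,\mu)$ fails the stated conditions.

If $y\in\La^\vee$ is primitive and $\La_1=\La\cap y^\perp$, then the projection of $\La$ to $\Q y$ is generated by $y/(y,y)$. Hence, for some $\mu\in\La_1^\vee$,
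\begin{equation}\label{y}
\La=\La_1[t,\mu],\qquad t=\frac1{4Q(y)},\qquad\det\La=2t\det\La_1 .
\end{equation}

\begin{lem}\label{choose}
If $1\le r\le N$ and $V_\La$ exists, then $y$ can be chosen so that $\La_1$ is not exceptional.
\end{lem}
\begin{proof}
Only $n\le1$ needs an argument. Then $r\ge4$, so $Q(y)$ can be placed in any positive square class. We have $V_{\La_1}=V_\La\oplus\Q y$. For $n=1$ one class must be avoided. For $n=0$ choose $-Q(y)$ not represented by the definite binary space $V_\La$.
\end{proof}

For $r=N+1$, let $\Diff(\La)$ be the set of primes $p$ such that $\La\otimes\Q_p$ does not embed in $\LL\otimes\Q_p$. Equivalently, $\La\otimes\Q_p$ is not split, that is, not a sum of hyperbolic planes and a line. These are the finite places where the even Clifford algebra of $\La_\Q$ ramifies. That algebra ramifies at infinity because $r\equiv3\bmod 8$, so $\Diff(\La)$ has odd cardinality.

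\begin{lem}\label{dyadic}
Let $r=N+1$ and $p\in\Diff(\La)$. Suppose that $4Q(y)\in\Z_p$ for all $y\in\La^\vee$. Then $p=2$. Moreover $y$ in (\ref{y}) can be chosen so that $t\in\Z_2^\times$, the class of $\mu$ in $\La_1^\vee/\La_1$ has odd order, and $\Q(\sqrt{-\det\La_1})$ is ramified at $2$.
\end{lem}
\begin{proof}
For odd $p$ the hypothesis makes $\La\otimes\Z_p$ unimodular of odd rank, hence split. So $p=2$. The hypothesis now gives a Jordan splitting $\La\otimes\Z_2=J_0\oplus J_1\oplus J_2$, where $J_i$ is $2^i$-modular and $J_0$, $J_2$ are of even type. Thus $J_1$ has odd rank, and it has an orthogonal basis $x_1,x_2,\dots$ with $Q(x_i)\in\Z_2^\times$.

The lattice $J_0\oplus\frac12J_2$ is even unimodular, and the sum of such a lattice and $\Z_2x_1$ spans a split space. Hence $J_1$ has rank at least $3$. Among the values of $Q$ at $x_1,x_2,x_3$ and $x_1+x_2+x_3$, both odd classes modulo $4$ occur.

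Let $x$ be one of these vectors. Approximate $x/2$ by an element of $\La^\vee$, and divide by its (odd) content to get a primitive $y$. Then $2y\in\La\otimes\Z_2$, and $(y,2y)=4Q(y)$ is a unit congruent to $Q(x)$ modulo $4$. So $\Z_2\cdot2y$ splits off orthogonally, and $\mu$ has odd order. By (\ref{y}), the two classes of $Q(x)$ give values of $\det\La_1$ whose ratio is a unit congruent to $3$ modulo $4$. The two quadratic fields cannot both be unramified at $2$.
\end{proof}

\section{Models over $\Z$ and special cycles}

Let $\cS$ be the smooth model over $\Z$ of the Shimura stack $S$ of $\mathrm{GSpin}(\LL)$. The following facts are in \cite[\S4]{AGHMP}, \cite[\S6]{HMP} and \cite[\S2]{HM}, and include $p=2$.

The Kuga--Satake abelian scheme $\cA$ defines, over each $\Z_{(p)}$, a finite map from $\cS$ to a Siegel moduli stack. Over a connected base, the special endomorphisms of $\cA$ form a positive definite even lattice $V(\cA)$. They have $\ell$-adic realizations in a local system with fiber $\LL\otimes\Z_\ell$, and Frobenius invariant crystalline realizations. They also have horizontal realizations in a self-dual quadratic bundle $V_{\dR}$. The line bundle $\omega=F^1V_{\dR}$ is isotropic, and the Kodaira--Spencer map identifies the relative tangent bundle of $\cS$ with $\mathrm{Hom}(\omega,\omega^\perp/\omega)$.

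A special endomorphism $x\neq0$ extends over a square-zero thickening if and only if its crystalline realization remains orthogonal to $\omega$. Its deformation locus is, \'etale locally, a Cartier divisor. The obstruction identifies the normal bundle of this divisor with $\omega^{-1}$. Over $\C$, the bundle $\omega$ is the tautological bundle on the domain of isotropic lines $\C z\subset\LL_\C$ with $(z,\bar z)<0$, and the obstruction is induced by the section $o_x:z\mapsto(x,z)$ of $\omega^{-1}$. As in \cite{HMP}, we use the metric
\begin{equation}\label{metric}
\|z\|^2=|(z,\bar z)|/(4\pi e^{\gamma_0}),\qquad\gamma_0=-\Gamma'(1).
\end{equation}
Let $\Omega$ be the Chern form of $\omega^{-1}$, and put $\deg X=\int_{X(\C)}\Omega^{\dim X}$. We also put $R(x,z)=2|(x,z)|^2/|(z,\bar z)|$, so that $\|o_x\|^2=2\pi e^{\gamma_0}R(x,z)$.

Let $\cZ(\La)$ be the stack of isometric embeddings $\La\to V(\cA)$. It is finite and unramified over $\cS$. Its generic fiber $Z(\La)$ is smooth of dimension $n$, or empty. Let $M_\La\subset Z(\La)$ be the open and closed locus where $\La$ is primitive in the Betti realization. Then
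\begin{equation}\label{decomp}
Z(\La)=\coprod_{\La'}M_{\La'}.
\end{equation}
Put $D_\La=(\La^\vee/\La,-Q)$. The stack $M_\La$ is a finite disjoint union of Shimura varieties for $\mathrm{GSpin}(V_\La)$. On each of them, the discriminant form of the lattice $\La^\perp$ is identified with $D_\La$ by gluing.

Using the Segre class, define
\[
[\cZ(\La)]^{\vir}=\big\{c(\omega^{-1})^r\cap s(\cZ(\La),\cS)\big\}_{n+1}\in CH_{n+1}(\cZ(\La)).
\]
A basis of $\La$ exhibits $\cZ(\La)$ as an open and closed substack of a fiber product of $r$ special divisors. The class above is the part of their refined intersection product lying on it \cite[Chapters 6, 20]{Fu}, \cite{Vis}. On the generic fiber it is the fundamental class. Refined Gysin maps compose, so for $t>0$
\begin{equation}\label{product}
[\cZ(\La)]^{\vir}\cdot\cZ(t,\mu)=[\cZ(\La[t,\mu])]^{\vir}.
\end{equation}
Here, for an integral closed substack $Y\subset\cZ(\La)$ and $t\ge0$, we write
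\[
Y\cdot\cZ(t,\mu)=\big\{c(\omega^{-1})\cap s(Y_{t,\mu},Y)\big\}_{\dim Y-1},\qquad Y_{t,\mu}=Y\times_{\cZ(\La)}\cZ(\La[t,\mu]).
\]

\begin{lem}\label{proper}
If $n\le0$, or if $n=1$ and $\La$ is not exceptional, then $\cZ(\La)$ is proper over $\Z$.
\end{lem}
\begin{proof}
Take a point over the fraction field of a discrete valuation ring, and a prime $\ell$ invertible in that ring. Inertia acts on the Tate module of $\cA$ through $\mathrm{GSpin}(V_\ell)$, where $V_\ell$ is the complement of $\La$ in the $\ell$-adic realization. If $n\le0$, this group is a torus. If $n=1$, the space $V_\La$ is anisotropic at two or more primes, and we choose $\ell$ among them. In either case $\mathrm{GSpin}(V_\ell)$ has no nontrivial unipotent elements over $\Q_\ell$. So $\cA$ has potentially good reduction. Finiteness over the Siegel stack gives the valuative criterion.
\end{proof}

\begin{prop}\label{flat}
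Suppose that $n\ge1$ and that $\La$ is maximal at $p$. Over $\Z_{(p)}$, the stack $\cZ(\La)$ is a flat local complete intersection, and its virtual class is its fundamental class. It is normal if $n\ge2$.
\end{prop}
\begin{proof}
Let $\mathfrak r\subset\La/p\La$ consist of the vectors in the radical on which $Q$ vanishes. Then $Q/p$ is a well-defined quadratic form on $\mathfrak r$. It is anisotropic by maximality, so $\dim\mathfrak r\le2$.

Let $\xi$ be a point of $\cZ(\La)$ over $\F=\overline\F_p$. The differentials of the $r$ local equations are given by the isometric map $\La\otimes\F\to\omega_\xi^\perp/\omega_\xi$, whose kernel lies in $\mathfrak r\otimes\F$. If the kernel is zero, $\cZ(\La)$ is smooth of relative dimension $n$ at $\xi$. We claim that otherwise $\omega_\xi$ lies in the image of $\mathfrak r\otimes\F$.

The claim is clear if a vector of the kernel has nonzero image in $V_{\dR,\xi}$. If none has, some primitive $x\in\La\otimes W(\F)$ lies in $pP$, where $P$ is the crystalline lattice. Its reduction is isotropic for $Q/p$. So $\dim\mathfrak r=2$, and the inverse Frobenius transform $x'$ of $x$ reduces to the other isotropic line. Hence $\ord_p(x,x')=1$ and $x'\notin pP$. Since Frobenius carries $x'$ into $pP$, the reduction of $x'$ spans the Hodge line $\omega_\xi$. This proves the claim.

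Stratify the locus where the kernel is nonzero by smooth substacks on which the image of $\mathfrak r\otimes\mathcal O$ has constant rank. This image is a horizontal subbundle of rank at most $2$ which contains $\omega$. By Kodaira--Spencer, each stratum has dimension at most $1$. So the special fiber has dimension at most $n$, and the $r$ equations define a flat complete intersection. For $n\ge2$ it is regular in codimension one, hence normal.
\end{proof}

\section{Heights and arithmetic degrees}

By \cite[\S5.2]{MP}, the coarse space of $\cS$ is open in a projective $\Z$-scheme $\cS^*$ whose generic fiber is the Baily--Borel compactification. A power of $\omega$ extends to an ample line bundle on $\cS^*$. The boundary strata are flat over $\Z$, so the boundary has fibers of dimension at most $1$.

Choose sections $s_i$ generating some $\omega^b$ on $\cS^*_\C$, and put $\phi=\frac1b\log\sum\|s_i\|^2$. Then $e^{-\phi}\|\cdot\|^2$ is a Fubini--Study metric.

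\begin{lem}\label{bounded}
The function $\phi$ tends to $+\infty$ at the boundary. The forms $d\phi$ and $dd^c\phi$ are bounded for the invariant metric.
\end{lem}
\begin{proof}
Cover $S(\C)$ by finitely many Siegel sets, each placed in the tube domain $\{x+iy\}$ of its cusp. There $\phi=\log|Q(y)|+\frac1b\log\sum|f_i|^2$ with $f_i$ holomorphic. By \cite{BB}, the $f_i$ extend continuously, without common zero, to the compact Satake closure of the Siegel set. So $\sum|f_i|^2$ is bounded above and away from zero. The same holds on a larger Siegel set containing the unit neighborhood of the first. Cauchy's estimates therefore bound the derivatives of the second term.

The affine automorphisms of the tube act transitively and change $\log|Q(y)|$ by constants. So the derivatives of the first term have constant length. Finally, $|Q(y)|$ tends to infinity as one leaves the compact subsets of a Siegel set.
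\end{proof}

Fix a smooth concave function $\chi$ with $\chi(x)=x$ for $x\le0$ which is constant for $x\ge1$. Put $\phi_j=j+\chi(\phi-j)$ and $\|\cdot\|_j^2=e^{\phi_j-\phi}\|\cdot\|^2$. Near the boundary, $\|\cdot\|_j$ is a constant multiple of the Fubini--Study metric. On any compact subset of $S(\C)$ it equals $\|\cdot\|$ for large $j$. By the lemma, its Chern form is bounded independently of $j$.

Let $Y$ be an integral stack of dimension $d$, finite over $\cS$. Let $\overline Y$ be the normalization of $\cS^*$ in its function field, weighted by the inverse order of the generic stabilizer. If $Y$ lies in characteristic $p$, put
\[
h(Y)=\deg_{\F_p}\big(c_1(\omega^{-1})^d\cap\overline Y\big)\log p .
\]
Suppose instead that $Y$ is horizontal and \emph{special}, meaning that $Y_\Q$ is finite \'etale over a component of some $Z(\La)$. Then put
\[
h(Y)=\lim_{j\to\infty}\widehat{\deg}\big(\hat c_1(\omega^{-1},\|\cdot\|_j)^d\mid\overline Y\big),
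\]
using the heights of \cite{BGS}. The Lipschitz function $\phi$ is integrable on the arithmetic quotient $Y(\C)$, by reduction theory. The formula for a change of metric and dominated convergence now show that the limit exists and is independent of the choices. For proper $Y$ it is the usual height. The same approximation shows that $\deg S$ is an algebraic degree, hence rational.

\begin{lem}\label{induction}
Let $Y$ be vertical or special, of dimension $n+1$, and suppose that the boundary of $\overline Y$ contains no divisor. Let $\psi$ be a nonzero rational section of $\omega^b$ on $Y$. Assume that the horizontal components of $\dv\psi$ are special and that $\log\|\psi\|$ is integrable. Then
\[
b\,h(Y)+h(\dv\psi)=\int_{Y(\C)}\log\|\psi\|\ \Omega^n .
\]
The boundary hypothesis holds if $Y$ is finite over $\cZ(\La)$, where $n(\La)=n$ and $\La$ is not exceptional.
\end{lem}
\begin{proof}
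The formula holds for each $\|\cdot\|_j$ by \cite[\S3.2]{BGS}, and dominated convergence applies. For the last assertion use Lemma \ref{proper} if $n\le1$. In general, the boundary of $\overline Y$ has dimension at most $2$, and its vertical components have dimension at most $1$. This settles $n\ge3$. For $n=2$, a horizontal boundary divisor would give an isotropic plane in $V_\La$, and $\det V_\La$ would be a square.
\end{proof}

The function $h$ factors through $CH_{n+1}(\cZ(\La))$ for every $\La$. Indeed, rational equivalences come from substacks of dimension $n+2$, which are vertical. Their boundaries contain no divisor if $n\ge1$, and are empty if $n\le0$. We set
\[
h(\La)=h\big([\cZ(\La)]^{\vir}\big).
\]

\subsection*{The height term}
Let $L$ be as in Theorem 1 and put $g=n+1$. Embed $L$ primitively in some $\LL$, which is possible for large $N$. Put $\La=L^\perp$ and $M=M_\La$, and identify $L^\vee/L$ with $D_\La$. Thus $M$ is a finite union of copies of the Shimura variety of $L$, with the discriminant kernel as level.

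Suppose that $L$ is maximal. Then so is $\La$, and each $L\otimes\Z_p$ contains a vector of unit norm. By Witt's theorem and the reflection in that vector, $SO(\LL\otimes\Z_p)$ is transitive on the embeddings of $\La$. So $M=Z(\La)$ is a single copy. By Proposition \ref{flat}, $\cZ(\La)$ is a flat model of $M$. For $n\ge2$ it is the normalization of $\cS$ in $M$, which is the model of \cite{AGHMP}. Its special cycles are $\cZ(T,\mu)=\cZ(\La[T,\mu])$, and we put $h(T,\mu)=h(\La[T,\mu])$.

In general, let $m(\La')$ be the M\"obius function of the ordered set of even overlattices of $\La$. By (\ref{decomp}), the class $\sum m(\La')[\cZ(\La')]^{\vir}$ extends $[M]$. We put
\begin{equation}\label{hT}
h(T,\mu)=\sum_{\La'}m(\La')\Big(h(\La'[T,\mu])+\deg Z(\La'[T,\mu])\cdot\log\iota_{\La'}(T,\mu)\Big).
\end{equation}
The index $\iota_\La$ is the determinant of the map $\La\otimes\omega\to\La_0\otimes\omega$ of virtual conormal bundles. It equals $1$ for maximal $L$, so the two definitions agree. Let $Z(T,\mu)$ be the part of $Z(\La[T,\mu])$ lying over $M$. Its degree is $\sum m(\La')\deg Z(\La'[T,\mu])$.

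\subsection*{The archimedean term}
For $x\in L_\R$, the form $dd^c\int_1^\infty e^{-2\pi tR(x,z)}\,dt/t$ extends smoothly to a $(1,1)$-form $\varphi(x)$, with $\varphi(0)=\Omega$. The product $e^{-2\pi Q(x)}\varphi(x)$ is the Kudla--Millson form \cite{KM}, \cite[\S4]{Ku2}. Following \cite{GS}, define forms of top degree by
\[
\nu(\x)=\sum_{i=1}^ge^{-2\pi R(x_i,z)}\bigwedge_{j\ne i}\varphi(x_j),\qquad
\nu(T,\mu;v)=\sum_{\x\in\mu+L^g,\ Q(\x)=T}\nu(\x v^{1/2}).
\]
On each component of $M(\C)$, the letter $L$ stands here for the lattice attached to that component.

Choose an odd prime $p\nmid\det L$. There is a spherical Hecke operator $\alpha$ of $O(L\otimes\Q_p)$, of degree $1$, which makes the theta kernels of genus $g$ that are unramified at $p$ rapidly decreasing. This is Ichino's form \cite{Ic} of the regularization of \cite{KRa}. Put $\int_M^{\reg}\eta=\int_{M(\C)}\eta|\alpha$. This is the ordinary integral whenever $\eta$ is integrable.

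Choose a basis of $\Z^g$ in which $T=\diag(0_e,T_1)$ with $T_1$ nonsingular. Let $v_1$ be the block of $v$ corresponding to $T_1$, and let $v_0$ be its Schur complement, of size $e$. The number $\det v_0$ does not depend on the basis. Put
\begin{equation}\label{g}
\mathfrak g(T,\mu;v)=\lim_{t\to\infty}\Big(\int_1^t\int_M^{\reg}\nu(T,\mu;t'v)\,\frac{dt'}{t'}-\deg Z(T,\mu)\cdot\log\det(tv_0)\Big).
\end{equation}
Section 6 shows that the limit exists and does not depend on $\alpha$. This completes the definition (I.1).

\section{Local densities and Eisenstein series}

Let $P$ be an even $\Z_p$-lattice and $\mu\in(P^\vee/P)^j$. Restrict the self-dual Haar measure to $\mu+P^j$ and push it forward by $Q$. By the \emph{density} of $\mu+P^j$ at a nonsingular $T$ we mean the density of this measure at $T$, where the half-integral matrices have volume $1$. For $T>0$ of size $j$, put
\[
\gamma_\kappa(T,s)=(-1)^j\det(2T)^{\kappa+(s-j-1)/2}\prod_{i=0}^{j-1}\frac{2^{1-s/2}\,\pi^{\kappa+(s-i)/2}}{\Gamma(\kappa+(s-i)/2)} .
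\]
We substitute $\La$ for the moment matrix of one of its bases. Let $\alpha_p(\La,s)$ be the polynomial in $p^{-s}$ whose value at an integer $i\ge0$ is the density of embeddings $\La\to H^{k+i}$ over $\Z_p$. Define $\alpha_p^{\pr}$ in the same way with primitive embeddings. Put
\[
A(s)=2^{-s/2}\zeta(k+s)\prod_{i=1}^{k-1}\zeta(2i+2s)\prod_{l=2}^{2k}(2/\pi)^{s/2}\,\Gamma\Big(\frac{l+s}2\Big),
\]
\begin{equation}\label{a}
a(\La,s)=\deg(S)\,\frac{A(s)}{A(0)}\,\gamma_k(\La,s)\prod_p\alpha_p(\La,s).
\end{equation}
Define $a^{\pr}(\La,s)$ by the same formula with $\alpha_p^{\pr}$.

\begin{lem}\label{dens}
(i) We have $a(\La,s)=\sum_{\La'}[\La':\La]^{-s}a^{\pr}(\La',s)$.

(ii) The function $a^{\pr}(\La,s)$ is holomorphic at $s=0$. Its order there is at least the number of primes $p$ at which $\La$ has no primitive embedding in $\LL\otimes\Z_p$.

(iii) Let $r=N+1$. Then $a(\La,-s)=-a(\La,s)$. If $\Diff(\La)=\{p\}$ then $a'(\La,0)\in\Q\log p$, and if $|\Diff(\La)|>1$ then $a'(\La,0)=0$.
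\end{lem}
\begin{proof}
By a linear change of variables, the embeddings whose saturation $\La'_p$ has index $d$ over $\La_p$ have density $d^{\,r+1-2k-2s}\alpha_p^{\pr}(\La',s)$. Also $\gamma_k(\La,s)=[\La':\La]^{2k+s-r-1}\gamma_k(\La',s)$. This gives (i).

For $r\ge1$, the product of the densities agrees, up to finitely many Euler factors, with
\[
\zeta(k+s)^{-1}\prod_{1\le i\le r/2}\zeta(2k-2i+2s)^{-1},
\]
multiplied for even $r$ by $L(k-r/2+s,\chi_\La)$ \cite{Ka}. Here $\chi_\La$ is the quadratic character of $(-1)^{r/2}\det\La$, which is odd if $r=N$. This gives (ii).

For $r=N+1$ these zeta factors cancel against $A(s)$, as do the gamma factors. We obtain
\[
a(\La,s)=c\,(\tfrac12\det\La)^{s/2}\prod_pF_p(p^{-s}),
\]
where the $F_p\in\Q[X]$ are the normalized Siegel series, almost all equal to $1$. The constant $c$ is rational, because $\gamma_k(\La,0)$ and $\zeta(k)\prod_{i<k}\zeta(2i)$ both lie in $\Q\pi^{k^2}$. By Katsurada's functional equation \cite[Theorem 3.2]{Ka}, the function $|\frac12\det\La|_p^{-s/2}F_p(p^{-s})$ is odd in $s$ for $p\in\Diff(\La)$, and even otherwise. This gives (iii).
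\end{proof}

Let $n\ge0$ and $1\le g\le n+1$. Let $\rho_\La$ be the Weil representation of $Mp_{2g}(\Z)$ on $\C[D_\La^g]$, and put
\[
E^g_\La(\tau,s)=\sum_{\gamma\in\Gamma_\infty\backslash Mp_{2g}(\Z)}\big(\det(v)^{s/2}\fe_0\big)\big|_{\kappa,\rho_\La}\gamma .
\]
Its expansion involves the terms $q^T\fe_\mu$ with $T+Q(\mu)$ half-integral. If $\La=L^\perp$ and $g=n+1$, its components are the series $E_\mu$ of Theorem 1. We regard $E^g_{\La'}$ as a form of type $\rho_\La$, with $\mu$-component zero unless $\mu\in(\La'^\vee)^g$. Put
\[
\cE^g_\La(\tau,s)=\sum_{\La'}[\La':\La]^{-s}\,a^{\pr}(\La',s)\,E^g_{\La'}(\tau,s).
\]
We only use $g=1$ and $g=n+1$. In both cases these series are holomorphic at $s=0$. This is classical for $g=1$, and for $g=n+1$ the point $s=0$ lies on the unitary axis.

For $T$ of size $j$, let
\[
\xi(v,T;\alpha,\beta)=\int_{\Sym_j(\R)}e^{-2\pi i\tr Tx}\det(x+iv)^{-\alpha}\det(x-iv)^{-\beta}\,dx,
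\]
\[
\cW_T(v,s)=e^{2\pi ij(n-2)/8}\,e^{2\pi\tr Tv}\det(v)^{s/2}\,\xi(v,T;\kappa+\tfrac s2,\tfrac s2).
\]
For nonsingular $T$, the coefficient of $q^T\fe_\mu$ in $E^g_\La$ is $\cW_T(v,s)\prod_p\delta_p(T,\mu;s)$. Here $\delta_p$ is a polynomial in $p^{-s}$ with the following property \cite[Appendix]{Ku1}. If $i\geq0$ and $P$ is the complement of a primitive embedding $\La\otimes\Z_p\to H^{k+i}$, then $\delta_p(T,\mu;i)$ is the density of $\mu+P^g$ at $T$. The root of unity in $\cW_T$ is the product of the finite Weil indices.

We need the following facts from \cite[Theorems 3.1, 4.2]{Sh}. For nonsingular $T$, the function $\cW_T$ is entire in $s$. If $T$ has a negative eigenvalue, $\cW_T(tv,s)$ decays exponentially as $t\to\infty$. If $T>0$, then $\cW_T=\gamma_\kappa(T,s)\,w_T(v,s)$, where $w_T$ is Shimura's normalized confluent hypergeometric function. It is entire, $w_T(v,0)=1$, and $w_T(tv,s)$ is bounded for $t\ge1$. It is even in $s$ if $T$ has size $n+1$. The estimates are locally uniform in $s$.

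For large $\operatorname{Re}s$, the defining integral of $w_T$ gives $w_T(tv,s)=1+O(1/t)$. By the three circles theorem, for each compact set of $s$ there is then an $\epsilon>0$ with
\begin{equation}\label{w}
w_T(tv,s)=1+O(t^{-\epsilon}).
\end{equation}

\begin{lem}\label{pos}
For $T>0$, the coefficient of $q^T\fe_\mu$ in $\cE^g_\La$ is $a(\La[T,\mu],s)\,w_T(v,s)$.
\end{lem}
\begin{proof}
An embedding of $\La[T,\mu]$ in $H^{k+i}$ over $\Z_p$ restricts to an embedding of $\La$, with some saturation $\La'_p$ and complement $P$. The restriction can be extended only if $\mu\in(\La_p'^\vee)^g$. Its extensions are then given by the elements of $\mu+P^g$ with moment matrix $T$.

The self-dual measure on $H^{k+i}\otimes\Q_p$ is the product of those on $\La\otimes\Q_p$ and $P\otimes\Q_p$. The first of these gives $\La^\vee\otimes\Z_p$ the volume $|\det\La|_p^{-1/2}$. By Fubini's theorem,
\[
\alpha_p(\La[T,\mu],s)=|\det\La|_p^{-g/2}\sum_{\La'_p}[\La'_p:\La_p]^{r+1-2k-2s}\,\alpha_p^{\pr}(\La',s)\,\delta_p^{\La'}(T,\mu;s)
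\]
at all large integers $s$, hence identically. From the definition of $\gamma$,
\[
\gamma_k(\La[T,\mu],s)=(\det\La)^{-g/2}\gamma_k(\La,s)\,\gamma_\kappa(T,s).
\]
Multiply these identities and proceed as in Lemma \ref{dens}(i).
\end{proof}

\begin{prop}\label{odd}
We have $\cE^{n+1}_\La(\tau,-s)=-\cE^{n+1}_\La(\tau,s)$.
\end{prop}
\begin{proof}
By the general functional equation, each component of $\cE^{n+1}_\La(\tau,s)+\cE^{n+1}_\La(\tau,-s)$ is the Eisenstein series of a meromorphic section $\Phi_\infty^\kappa(s)\otimes\Psi(s)$, where $\Phi^\kappa_\infty$ has scalar weight $\kappa$. Its coefficients with $T>0$ vanish, by Lemma \ref{pos}, Lemma \ref{dens}(iii) and the evenness of $w_T$.

Take $s$ generic with large real part. The restriction of $\Psi(s)$ to the big cell is an integrable function on $\Sym_{n+1}(\A_f)$. Its Fourier transform is continuous and vanishes at all positive definite rational $T$. These are dense in $\Sym_{n+1}(\A_f)$. So $\Psi(s)$ vanishes on the big cell, and hence everywhere.
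\end{proof}

\begin{prop}\label{asym}
Let $b(T,\mu;v)$ be the coefficient of $q^T\fe_\mu$ in $(\cE_\La^{n+1})'(\tau,0)$, and put $\tilde\La=\La[T,\mu]$. As $t\to\infty$, up to an error $O(t^{-\epsilon})$,
\[
b(T,\mu;tv)=\begin{cases}
a'(\tilde\La,0)&\text{if }T>0,\\[2pt]
2a'(\tilde\La,0)+a(\tilde\La,0)\log\dfrac{\det(tv_0)}{\iota_\La(T,\mu)^2}&\text{if }T\ge0,\ \det T=0,\\[2pt]
0&\text{otherwise.}
\end{cases}
\]
\end{prop}
\begin{proof}
Let $g=n+1$. We may assume that $T=\diag(0_e,T_1)$, with $T_1$ nonsingular of size $j$. The cosets in the Eisenstein sum whose lower left block has rank $l$ are indexed by pairs $(U,B)$. Here $U$ is a primitive $g\times l$ matrix modulo $GL_l(\Z)$, and $B\in\Sym_l(\Q)$. The automorphy factor is a constant times $\det(\tau[U]+B)$ \cite{Ma}.

Apply Poisson summation in $B$, for large $\operatorname{Re}s$. The matrix $U$ contributes to the index $T$ only if its span contains the image of $T$. So we may take $U=\diag(U_0,1_j)$, with $U_0$ of size $e\times i$. The contribution is a multiple, independent of $v$, of
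\[
\det(v)^{s/2}\,\xi\big(v[U],\diag(0_i,T_1);\kappa+\tfrac s2,\tfrac s2\big).
\]
Integrate out the variables outside the lower right block \cite[\S4]{Sh}. The factor $\xi$ becomes a function of $s$ times
\[
\det(v_0[U_0])^{(i-e)/2-s}\det(v_1)^{-i/2}\,\xi\big(v_1,T_1;\kappa+\tfrac{s-i}2,\tfrac{s-i}2\big).
\]
Hence the coefficient of $q^T\fe_\mu$ in $\cE^g_\La$ has the form
\[
\sum_{i=0}^eP_i(v,s),\qquad P_i(v,s)=B_i(v_0,s)\,\cW_{T_1}(v_1,s-i),
\]
where $B_i$ is homogeneous in $v_0$ of degree $d_i(s)=\frac12\big((e-2i)s-i(e-i)\big)$. For generic $s$ these degrees are distinct. Scaling $v_0$ therefore separates the terms, and each $B_i$ continues meromorphically in $s$. Since $d_e(s)=d_0(-s)$, Proposition \ref{odd} gives $P_e(v,s)=-P_0(v,-s)$.

Write $\mu=(\mu_0,\mu_1)$. The terms with $i=0$ come from $Mp_{2j}(\Z)$. In $E^g_{\La'}$ they vanish unless $\mu_0\in(\La')^e$, that is, unless $\La'\supset\La_0$. In that case they give $\det(v_0)^{s/2}$ times the $(T_1,\mu_1)$-coefficient of $E^j_{\La'}$. For $T_1>0$, Lemma \ref{pos} applied to $\La_0$ (or Lemma \ref{dens}(i) if $j=0$) yields
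\[
P_0(v,s)=\iota_\La(T,\mu)^{-s}\det(v_0)^{s/2}\,a(\tilde\La,s)\,w_{T_1}(v_1,s).
\]

Now replace $v$ by $tv$, and compute the derivative at $s=0$ by Cauchy's formula on a small circle which avoids all poles. If $T_1$ has a negative eigenvalue, all terms decay exponentially. Otherwise the terms with $0<i<e$ are $O(t^{-1/4})$, because $d_i(0)\le-\frac12$. By (\ref{w}), if the radius is small enough, we may replace $w_{T_1}$ by $1$ in the remaining terms. There is one such term if $e=0$. If $e>0$ there are two, and they contribute equally.
\end{proof}

\section{Borcherds relations on special cycles}

In this section the genus is $1$, and we drop it from the notation. For a weakly holomorphic form $f=\sum c(t,\mu)q^t\fe_\mu$ of weight $1-n/2$ and type $\bar\rho_\La$, let $\Theta(f)$ be its regularized theta lift to $Z(\La)(\C)$ \cite{Bo1}. On $M_{\La'}$ this is the lift of the trace of $f$ to $D_{\La'}$. For a series $G=\sum b(t,\mu;v)q^t\fe_\mu$ and $t\ge0$, let $[G](t,\mu)$ be the limit of $b(t,\mu;v)$ as $v\to\infty$, after subtracting a multiple of $\log v$. Put $\varepsilon=1$ if $n\ge1$, and $\varepsilon=\frac12$ if $n=0$.

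We use four known results. In the first two, $\La$ is not exceptional.
\begin{enumerate}
\item[(A)] \cite{Ku2} For $n\ge1$ and $t>0$, the special divisor $Z(t,\mu)$ on $M_{\La'}$ has degree $\deg M_{\La'}$ times the $(t,\mu)$-coefficient of $E_{\La'}(\tau,0)$.
\item[(B)] (\cite{Ku2} for $n\ge1$, \cite{Sc} for $n=0$.) The function $\Theta(f)$ is integrable, and
\[
\frac12\int_{M_{\La'}(\C)}\Theta(f)\,\Omega^n=\varepsilon\deg M_{\La'}\sum_{t\ge0,\ \mu}c(-t,\mu)\,[E'_{\La'}(\cdot,0)](t,\mu).
\]
\item[(C)] \cite[Theorem A]{HMP} Let $\ell$ be a prime, and let $\cS_\ell\to\cS[1/\ell]$ be the finite \'etale cover attached to the lattice $\ell\LL$. Let $\tilde f$ be a weakly holomorphic form of weight $1-N/2$ for this lattice, with sufficiently divisible integral coefficients $\tilde c$. There is a rational section $\psi$ of $\omega^{\tilde c(0,0)}$ on $\cS_\ell$ with divisor $\sum_{t>0,\beta}\tilde c(-t,\beta)\cZ(t,\beta)$, such that $-\log\|\psi\|^2=\Theta(\tilde f)$ for the metric (\ref{metric}).
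\item[(D)] \cite{Bo2,McG} A formal series $\sum_{t\ge0}d(t,\mu)q^t\fe_\mu$, supported on $t+Q(\mu)\in\Z$ and even in $\mu$, is a holomorphic modular form of weight $\kappa$ and type $\rho_\La$ if and only if $\sum c(-t,\mu)d(t,\mu)=0$ for all $f$. The spaces of holomorphic and of weakly holomorphic forms have bases with rational coefficients.
\end{enumerate}

\begin{prop}\label{degree}
For $r\le N$, we have $\deg Z(\La)=a(\La,0)$ and $\deg M_\La=a^{\pr}(\La,0)$.
\end{prop}
\begin{proof}
In each rank the two assertions are equivalent, by (\ref{decomp}) and Lemma \ref{dens}(i). They are trivial for $r=0$. If $V_\La$ does not exist, both sides vanish by the Hasse principle and Lemma \ref{dens}(ii). Otherwise write $\La=\La_1[t,\mu]$ as in Lemma \ref{choose}. By (A) and induction on $r$, $\deg Z(\La)$ is the $(t,\mu)$-coefficient of $\cE_{\La_1}(\tau,0)$. This is $a(\La,0)$ by Lemma \ref{pos}.
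\end{proof}

\begin{lem}\label{hol}
If $\La$ is not exceptional, then $\cE'_\La(\tau,0)-\sum_{\La'}\deg M_{\La'}\cdot E'_{\La'}(\tau,0)$ is a holomorphic modular form.
\end{lem}
\begin{proof}
The difference is a linear combination of those $E_{\La'}(\tau,0)$ for which $a^{\pr}(\La',s)$ has order at most $1$ at $s=0$. For $n\ge3$ these series are holomorphic by absolute convergence. For $n=0$ and $n=2$ they are holomorphic by Hecke's theorem, since the quadratic character is nontrivial.

Let $n=1$. The space $V_\La$ is anisotropic at two or more primes. By Lemma \ref{dens}(ii), $\La'$ embeds primitively in $\LL\otimes\Z_p$ for one such prime $p$. For $t<0$ we have $\cW_t(v,0)=0$. The product of the local factors $\delta(t,\mu;s)$ over all primes is $L(1+s,\chi_t)/\zeta(2+2s)$, with $\chi_t$ quadratic, up to finitely many factors. The character $\chi_t$ is trivial only if $V_\La$ has the determinant of $H\oplus\langle t\rangle$. In that case $V_\La\otimes\Q_p$ does not represent $t$, so $\delta_p(t,\mu;0)=0$ and the pole is cancelled.

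Thus the harmonic form $E_{\La'}(\tau,0)$ has no terms with $t<0$. Its shadow is then a constant modular form of weight $\frac12$, so it is zero.
\end{proof}

The stack $\cZ(\La)$ need not be flat, so (C) cannot be applied to it directly. We shall obtain all the relations we need by restriction from the covers $\cS_\ell$.

Let $\ell\nmid\det\La$. Then $(\ell\La)^\vee/\ell\La=(\La^\vee/\La)\oplus D_1$, where $D_1=\ell^{-1}\La/\ell\La$. Let $\theta_{\mu,\beta}$ be the theta series of the coset $(\mu,\beta)$. For a weakly holomorphic form $f_1$ of weight $1-N/2$ for the dual Weil representation of $D_1$, put
\[
\langle f_1,\theta\rangle=\sum_{\mu,\beta}f_{1,\beta}\,\theta_{\mu,\beta}\,\fe_\mu .
\]
This form has weight $1-n/2$ and type $\bar\rho_\La$. We call it an \emph{$\ell$-contraction}.

\begin{lem}\label{contr}
Every $f$ with rational coefficients is a finite sum of $\ell$-contractions of forms with rational coefficients. The primes $\ell$ can be taken outside any given finite set.
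\end{lem}
\begin{proof}
Weakly holomorphic forms are the global sections of algebraic vector bundles on the open modular curve, viewed as an orbifold. Its coarse space is affine, so taking global sections is exact. Contraction is a map of such bundles, with matrix $(\theta_{\mu,\beta}(\tau))$.

Fix $\tau$. The functions
\[
z\longmapsto\vartheta_\mu(z)=\sum_{\lambda\in\mu+\La}q^{Q(\lambda)}e^{2\pi i(\lambda,z)}
\]
on $\La_\R$ are linearly independent. For all large $\ell$, the vectors $(\vartheta_\mu(z))_\mu$ with $z\in\ell^{-1}\La$ therefore span $\C[D_\La]$. They are linear combinations of the vectors $(\theta_{\mu,\beta}(\tau))_\mu$. So $\ell$-contraction is surjective on the fiber at $\tau$ for all large $\ell$.

By quasi-compactness, finitely many $\ell$ give a surjection of bundles, and hence of global sections. The map respects the rational structures in (D).
\end{proof}

Assume that $\La$ is not exceptional, and let $Y\subset\cZ(\La)$ be an integral closed substack of dimension $n+1$. Put
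\[
h(Y;t,\mu)=\begin{cases}h(Y)&\text{if $t=0$ and }Y_{0,\mu}=Y,\\ h(Y\cdot\cZ(t,\mu))&\text{otherwise.}\end{cases}
\]
For horizontal $Y$, the second line is the height of a divisor on $Y$. For vertical $Y$, it is the height of a class of vertical $n$-cycles. This is well defined, because either $n\ge2$ or $\cZ(\La)$ is proper.

\begin{prop}\label{relation}
For every $f$,
\[
\sum_{t\ge0,\ \mu}c(-t,\mu)\,h(Y;t,\mu)=-\frac12\int_{Y(\C)}\Theta(f)\,\Omega^n .
\]
\end{prop}
\begin{proof}
It suffices to prove the identity modulo $\Q\log\ell$ when $f=\langle f_1,\theta\rangle$ is a rational $\ell$-contraction and $Y$ does not lie in characteristic $\ell$. Indeed, we may then apply Lemma \ref{contr} with two disjoint sets of primes, and use the linear independence of their logarithms. We may assume that the coefficients $c_1$ of $f_1$ are sufficiently divisible integers.

Let $Y'$ be an irreducible component of $Y\times_\cS\cS_\ell$. On $Y'$, the $\ell$-adic realization of $\La$ gives a constant orthogonal decomposition $\ell^{-1}\LL/\ell\LL=D_1\oplus D_2$. The subgroup $\ell D_2$ is isotropic and equal to its orthogonal complement in $D_2$. Its characteristic function is therefore invariant under the Weil representation. Apply (C) to $\tilde f=f_1\otimes1_{\ell D_2}$, obtaining a section $\psi$.

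The branches of $\dv\psi$ along $Y'$ belong to the nonzero $x\in\ell^{-1}\La+V(\cA)$. Write $x=\lambda+x_\perp$, with $\lambda\in(\ell\La)^\vee$ and $x_\perp\perp\La$. Let $(\mu,\beta)$ be the class of $\lambda$, choose a lift of $\mu$ to $\La^\vee$, and put $t=Q(x_\perp)$. The condition on $x$ says exactly that $\mu+x_\perp\in V(\cA)$. So the pullback of the branches to $Y'$ is the disjoint union, over $(\lambda,t)\ne(0,0)$, of the stacks $Y'_{t,\mu}$, with multiplicities $c_1(-t-Q(\lambda),\beta)$. For fixed $(t,\mu)$ these multiplicities add up to $c(-t,\mu)$, except that the term $c_1(0,0)$ is missing from $c(0,0)$. That term is the weight of $\psi$.

If $Y$ is vertical, cap the relation $\dv\psi=c_1(0,0)\,\omega$ with $[Y']$. All branches have normal bundle $\omega^{-1}$, so their Gysin pullbacks are the classes $Y'\cdot\cZ(t,\mu)$. Taking degrees gives the assertion, with right side zero.

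Let $Y$ be horizontal. The branches which contain $Y'$ have $t=0$ and $x=\lambda$. Let $m_\lambda$ be their multiplicities. Divide $\psi$ by local equations of these branches, raised to the powers $m_\lambda$, and identify their normal bundles with $\omega^{-1}$ by the obstruction. This gives a nonzero rational section $\psi_Y$ of $\omega^b$ on $Y'$, where $b=\sum c(0,\mu)$, summed over the $\mu$ with $Y_{0,\mu}=Y$. Its divisor is $\sum c(-t,\mu)\,Y'\cdot\cZ(t,\mu)$, summed over the remaining pairs. Over $\C$, the section $\psi_Y$ is the restriction of $\psi\prod o_\lambda^{-m_\lambda}$. This is the algebraic form of Borcherds' embedding trick used in \cite{HMP}.

We compute the norm of $\psi_Y$. Near a general point of $Y'(\C)$, the lift $\Theta(\tilde f)$ is a continuous function plus the constant term at $s=0$ of
\[
\sum_\lambda m_\lambda\int_1^\infty e^{-2\pi vR(\lambda,z)}v^{-s-1}\,dv
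\]
\cite[\S6]{Bo1}. The constant term of the integral is $0$ if $R=0$. As $R\to0^+$, it is
\[
-\log(2\pi e^{\gamma_0}R)+o(1)=-\log\|o_\lambda\|^2+o(1).
\]
Hence $-\log\|\psi_Y\|^2$ is the value of the regularized integral $\Theta(\tilde f)$ on $Y'(\C)$. There the decomposition $x=\lambda+x_\perp$ factors the theta kernel, so this value is $\Theta(f)$. It is integrable by (B).

Apply Lemma \ref{induction} to $\psi_Y$ on the normalization of $Y$ in $Y'$, and divide by the degree over $Y$. The components of the divisor in characteristic $\ell$ contribute an element of $\Q\log\ell$.
\end{proof}

Let $\Delta(\La)$ be the error in Theorem 2. Thus $\Delta(\La)=h(\La)+a'(\La,0)$ for $r\le N$, and $\Delta(\La)=h(\La)+\frac12a'(\La,0)$ for $r=N+1$.

\begin{thm}\label{modular}
Suppose that $n\ge0$ and that $\La$ is not exceptional. There is a holomorphic modular form $F_\La=\sum d(t,\mu)q^t\fe_\mu$ of weight $1+n/2$ and type $\rho_\La$ such that
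\[
d(0,0)=\Delta(\La),\qquad d(t,\mu)=\Delta(\La[t,\mu])\quad\text{for }t>0.
\]
\end{thm}
\begin{proof}
Represent $[\cZ(\La)]^{\vir}$ by a cycle $\sum m_YY$, and put
\[
d(t,\mu)=\sum_Ym_Y\,h(Y;t,\mu)+\varepsilon\,[\cE'_\La(\cdot,0)](t,\mu).
\]
This is even in $\mu$. The generic fiber of the cycle is $\coprod M_{\La'}$. By Proposition \ref{relation} and (B), the pairing of $f$ with the first term is
\[
-\varepsilon\sum_{\La'}\deg M_{\La'}\sum_{t,\mu}c(-t,\mu)\,[E'_{\La'}(\cdot,0)](t,\mu).
\]
By Lemma \ref{hol} and (D), its pairing with the second term is the negative of this. So $F_\La$ is modular, by (D).

For $t>0$, the value of $d(t,\mu)$ follows from (\ref{product}), Lemma \ref{pos} and (\ref{w}). It remains to see that $\varepsilon[\cE'_\La(\cdot,0)](0,0)=a'(\La,0)$. For $n=0$ this is Proposition \ref{asym}. For $n\ge1$, the $(0,0)$-coefficient of $\cE_\La$ is $a(\La,s)v^{s/2}$ plus a multiple of $v^{-(n+s)/2}$, and the second term does not contribute to the limit.
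\end{proof}

\section{The heights of special cycles}

\begin{lem}\label{vanish}
(a) Let $f=\sum c(t)q^t$ be a holomorphic modular form of positive integral weight on $\Gamma(m)$, and let $p\nmid m$. If $c(t)=0$ whenever $\ord_pt\le0$, then $f=0$.

(b) Let $F$ be a holomorphic modular form of weight $2$ and type $\rho_\La$. Suppose that the $t>0$ which occur in $F$ lie in $c\,N_{K/\Q}(K^\times)$, for a real quadratic field $K$ and some $c\in\Q^\times$. Then $F=0$.

(c) Let $F$ be a holomorphic modular form of weight $5/2$ and type $\rho_\La$. If the $t>0$ which occur in $F$ lie in one square class, then $F=0$.
\end{lem}
\begin{proof}
(a) The form $f$ is invariant under translation by $m/p$. The associated function on $SL_2(\Q)\backslash SL_2(\A)$ is therefore invariant under $SL_2(\Z_p)$ and under $\left(\begin{smallmatrix}1&1/p\\0&1\end{smallmatrix}\right)\in SL_2(\Q_p)$. These generate $SL_2(\Q_p)$. By strong approximation the function is constant, and so it is zero.

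In (b) and (c), the span of the components of $F$ is stable under $Mp_2(\Z)$. After rescaling $\tau$, it has a basis of forms $f=\sum c(t)q^t$ with character on some $\Gamma_0(m)$, which satisfy a support condition of the same kind. Then (c) follows from the theorem of Vign\'eras \cite{Vig}: a nonzero such form of half-integral weight, supported on finitely many square classes, has weight $\frac12$ or $\frac32$.

(b) For almost all primes $\ell$ inert in $K$, we have $c(\ell t)=0$ whenever $\ell\nmid t$. So $T_\ell f=0$, by (a). If $f\ne0$, some Hecke eigenform has eigenvalue $0$ at all these $\ell$. It is not an Eisenstein series, since $\chi_1(\ell)+\chi_2(\ell)\ell\ne0$ for Dirichlet characters $\chi_i$. So there is a newform of weight $2$ equal to its twist by the character of $K$. This forces $K$ to be imaginary \cite[Theorem 4.5]{Ri}, a contradiction.
\end{proof}

\begin{prop}\label{top}
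We have $\Delta(\La)=0$ for $r=N+1$.
\end{prop}
\begin{proof}
If $\cZ(\La)$ has a point in characteristic $p$, the $\ell$-adic realizations show that $\Diff(\La)=\{p\}$. Together with Lemma \ref{dens}(iii), this gives $\Delta(\La)\in\Q\log p$ if $\Diff(\La)=\{p\}$, and $\Delta(\La)=0$ if $|\Diff(\La)|>1$.

Suppose that the assertion fails for some $\La$ with $\Diff(\La)=\{p\}$. Among these lattices choose $\La$ with $\ord_p\det\La$ minimal. Let $y\in\La^\vee$ be primitive, and write $\La=\La_1[t_0,\mu_0]$ as in (\ref{y}). Choose a $\Q$-linear map $\C\to\Q$ which sends $\log p$ to $1$ and the logarithms of the other primes to $0$. Apply it to the coefficients of $F_{\La_1}$. By (D), the result $F$ is again a modular form of weight $1$ and type $\rho_{\La_1}$. Its $(t_0,\mu_0)$-coefficient is nonzero. By minimality and (\ref{y}), every $t$ occurring in $F$ satisfies $\ord_pt\ge\ord_pt_0$.

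Write the level of $\La_1$ as $p^em$ with $p\nmid m$. The rank of $\La_1$ is even, so $SL_2(\Z/p^em)$ acts on the span of the components of $F$. If $\ord_pt_0\ge0$, translation by $m$ acts trivially on this span. So does its normal closure, which is $SL_2(\Z/p^e)$. Hence
\begin{equation}\label{level}
\ord_pt_0\ge0\quad\Longrightarrow\quad\text{the components of $F$ are modular on }\Gamma(m).
\end{equation}
Lemma \ref{vanish}(a) now excludes $\ord_pt_0\ge1$. Since $t_0=1/(4Q(y))$ and $y$ was arbitrary, we have $4Q(y)\in\Z_p$ for all $y\in\La^\vee$.

By Lemma \ref{dyadic}, $p=2$. Choose $y$ as in that lemma, so that (\ref{level}) applies. Let $\chi$ be the character of $\Q(\sqrt{-\det\La_1})$. It is ramified at $2$, so there is an odd $d\equiv1\bmod m$ with $\chi(d)=-1$. Choose $\gamma\in SL_2(\Z)$ congruent to $\diag(d^{-1},d)$ modulo $2^em$. By the classical transformation law of theta series, $\rho_{\La_1}(\gamma)\fe_\mu=\chi(d)\fe_{d\mu}$. Since $\mu_0$ has odd order, $d\mu_0=\mu_0$. So $\gamma$ multiplies the $\mu_0$-component of $F$ by $-1$. But $\gamma\in\Gamma(m)$, so this component vanishes. This is a contradiction.
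\end{proof}

\begin{proof}[Proof of Theorem 2]
The degree formula is Proposition \ref{degree}. We prove $\Delta(\La)=0$ by induction on $n$, starting from Proposition \ref{top} for $n=-1$. We use repeatedly that a constant modular form of positive weight is zero.

Let $n=0$. Then $F_\La$ is constant, so $\Delta(\La)=0$. The same argument then applies when $n=1$ and $\La$ is not exceptional.

Let $n=2$, with $\La$ not exceptional. A coefficient of $F_\La$ with $t>0$ can be nonzero only if $\La[t,\mu]$ is exceptional. This means that $V_\La=H_\Q\oplus V_0$, where $V_0$ represents $t$. The plane $V_0$ is determined by $V_\La$, and it is a multiple of the norm form of the real quadratic field $\Q(\sqrt{\det V_\La})$. So $F_\La=0$ by Lemma \ref{vanish}(b). This gives $\Delta(\La)=0$, and also $\Delta(\La[t,\mu])=0$ for all $t>0$. By Lemma \ref{choose}, all lattices with $n=1$ are now covered.

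Let $n=3$. The $t>0$ for which $\La[t,\mu]$ is exceptional lie in one square class. So $F_\La=0$ by Lemma \ref{vanish}(c). This settles $n=3$ and the remaining lattices with $n=2$.

For $n\ge4$, the form $F_\La$ is constant by induction, and so $\Delta(\La)=0$.
\end{proof}

\noindent\textbf{Remark.} Let $r=N$, and suppose that $-D=-\det\La$ is a fundamental discriminant. Then $a(\La,s)$ is a constant multiple of $(D/\pi)^{s/2}\Gamma(1+\frac s2)L(1+s,\chi_{-D})$. In this case Theorem 2 has the shape of the Chowla--Selberg formula.

\section{The generating series}

Let $L$, $\La=L^\perp$, $M$ and $g=n+1$ be as in section 2, and put $V=L_\Q$. Write
\[
E'_\mu(\tau,0)=\sum_Tc(T,\mu;v)\,q^T .
\]

\begin{prop}\label{limit}
As $t\to\infty$,
\[
\deg(M)\,c(T,\mu;tv)=-2h(T,\mu)+\deg Z(T,\mu)\cdot\log\det(tv_0)+O(t^{-\epsilon}).
\]
\end{prop}
\begin{proof}
Each $\La'$ can be glued to the corresponding overlattice of $L$. The result is even unimodular of signature $(N,2)$, hence isometric to $\LL$. So $\deg M_{\La'}\ne0$. Propositions \ref{odd} and \ref{degree} give
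\[
\sum_{\La''\supset\La'}\deg M_{\La''}\cdot E^g_{\La''}(\tau,0)=0
\]
for every $\La'$. By descending induction, all $E^g_{\La'}(\tau,0)$ vanish. Differentiating the definition of $\cE^g$ and applying M\"obius inversion, we find
\[
\deg(M)\,(E^g_\La)'(\tau,0)=\sum_{\La'}m(\La')\,(\cE^g_{\La'})'(\tau,0).
\]
By Proposition \ref{asym} and Theorem 2, the $(T,\mu)$-coefficient of $(\cE^g_{\La'})'(\tau,0)$ at $tv$ is
\[
-2h(\La'[T,\mu])+\deg Z(\La'[T,\mu])\big(\log\det(tv_0)-2\log\iota_{\La'}(T,\mu)\big)+O(t^{-\epsilon}).
\]
This holds in all three cases of that proposition. Now compare with (\ref{hT}).
\end{proof}

For compact $M$ the next identity is due to Garcia and Sankaran \cite{GS}. We follow their argument, using the regularized Siegel--Weil formula.

\begin{prop}\label{lower}
We have $\displaystyle\int_M^{\reg}\nu(T,\mu;tv)=\deg(M)\cdot t\frac{d}{dt}c(T,\mu;tv)$.
\end{prop}
\begin{proof}
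At a base point of the domain, write $e^{-2\pi\tr Q(\x)}\nu(\x)=\tilde\nu(\x)\,\Omega^n$. Then $\tilde\nu$ is a Schwartz function on $V_\R^g$, and $\tilde\nu(0)=g$.

In the Fock model, $e^{-2\pi(Q+R)}$ is the constant $1$. The Kudla--Millson form is a multiple of $(\sum_az_a\eta_{a1})\wedge(\sum_az_a\eta_{a2})$, where $z_1,\dots,z_n$ are the variables of the positive directions and the $\eta_{ab}$ form a coframe \cite{KM}. So $\tilde\nu$ is a multiple of the sum of the squares of the maximal minors of an $n\times g$ matrix of variables. The double cover of $U(g)$ acts on these polynomials by right translation, twisted by $\det^{(n-2)/2}$. Hence $\tilde\nu$ spans the $SO(g)$-fixed line in the type $\det^\kappa\otimes\Sym^2(\C^g)^\vee$. It is also invariant under $O(n)\times O(2)$. Let $\tilde\Phi(s)$ be the standard section attached to $\tilde\nu$. Its value at the identity is $g$.

Consider the operator $\mathsf D=-2i\sum_{a\le b}v_{ab}\,\partial/\partial\bar\tau_{ab}$. It sends $c(v)q^T$ to $\frac d{dt}c(tv)|_{t=1}\,q^T$. On the group it is the action of an $O(g)$-fixed element $X\in\mathfrak p^-\simeq\Sym^2(\C^g)^\vee$. So $X\Phi^\kappa_\infty(s)$ is an $SO(g)$-fixed vector of the same type as $\tilde\Phi(s)$. The degenerate principal series contains each type at most once, and $\mathsf D\det(v)^{s/2}=\frac{gs}2\det(v)^{s/2}$. Therefore $X\Phi^\kappa_\infty(s)=\frac s2\tilde\Phi(s)$. It follows that
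\[
\mathsf DE'_\mu(\tau,0)=\tfrac12\tilde E_\mu(\tau,0),
\]
where $\tilde E_\mu$ is the Eisenstein series attached to the Schwartz function $\tilde\nu\otimes1_{\mu+\widehat L^g}$ on $V(\A)^g$.

Since $\dim V=g+1\ge3$, the value $\tilde E_\mu(\tau,0)$ is twice the regularized average of the theta kernel over $O(V)(\Q)\backslash O(V)(\A)$. This is the boundary case of the Siegel--Weil formula \cite{KRa}, \cite[Theorem 3.1]{Wu}. As in \cite[\S4]{Ku2}, the average may be taken over $SO(V)$ instead. Indeed, at infinity and at the regularizing prime, the Schwartz function is invariant under a reflection. At any other prime, every $SO(V)$-invariant functional on the Schwartz space of $V^g$ is $O(V)$-invariant, because $g<\dim V$.

The average over $SO(V)$ is the mean value over each of the Shimura varieties which make up $M$. Thus
\[
\tfrac12\deg(M)\,\tilde E_\mu(\tau,0)=\sum_T\Big(\int_M^{\reg}\nu(T,\mu;v)\Big)q^T .
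\]
Comparing coefficients gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem 1]
By Proposition \ref{lower}, the integral from $1$ to $t$ in (\ref{g}) equals
\[
\deg(M)\big(c(T,\mu;tv)-c(T,\mu;v)\big).
\]
By Proposition \ref{limit}, the limit in (\ref{g}) exists, and
\[
\mathfrak g(T,\mu;v)=-2h(T,\mu)-\deg(M)\,c(T,\mu;v).
\]
Hence $h(T,\mu)+\frac12\mathfrak g(T,\mu;v)=-\frac12\deg(M)\,c(T,\mu;v)$ for every $T$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AGHMP} F. Andreatta, E. Goren, B. Howard, K. Madapusi Pera, \emph{Faltings heights of abelian varieties with complex multiplication}, Ann. of Math. 187 (2018).
\bibitem{BB} W. Baily, A. Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966).
\bibitem{Bo1} R. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998).
\bibitem{Bo2} R. Borcherds, \emph{The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. 97 (1999).
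\bibitem{BGS} J.-B. Bost, H. Gillet, C. Soul\'e, \emph{Heights of projective varieties and positive Green forms}, J. Amer. Math. Soc. 7 (1994).
\bibitem{BBK} J. Bruinier, J. Burgos Gil, U. K\"uhn, \emph{Borcherds products and arithmetic intersection theory on Hilbert modular surfaces}, Duke Math. J. 139 (2007).
\bibitem{BY} J. Bruinier, T. Yang, \emph{Arithmetic degrees of special cycles and derivatives of Siegel Eisenstein series}, J. Eur. Math. Soc. 23 (2021).
\bibitem{Ch} R. Chen, \emph{Co-rank 1 arithmetic Siegel--Weil I: Local non-Archimedean}, arXiv:2405.01426.
\bibitem{CZ} R. Chen, B. Zhu, \emph{Arithmetic Siegel--Weil formula on the product of modular curves}, arXiv:2610.20575.
\bibitem{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{GS} L. Garcia, S. Sankaran, \emph{Green forms and the arithmetic Siegel--Weil formula}, Invent. Math. 215 (2019).
\bibitem{GK} B. Gross, K. Keating, \emph{On the intersection of modular correspondences}, Invent. Math. 112 (1993).
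\bibitem{HZZ} Q. He, Z. Zhang, B. Zhu, \emph{Weighted special cycles on Rapoport--Zink spaces with almost self-dual level}, arXiv:2504.07768.
\bibitem{HZ} Q. He, B. Zhu, \emph{Kudla--Rapoport conjecture for the product of Drinfeld spaces}, arXiv:2612.03101.
\bibitem{Ho} F. H\"ormann, \emph{The geometric and arithmetic volume of Shimura varieties of orthogonal type}, CRM Monograph Series 35, 2014.
\bibitem{HM} B. Howard, K. Madapusi, \emph{Kudla's modularity conjecture on integral models of orthogonal Shimura varieties}, arXiv:2211.05108.
\bibitem{HMP} B. Howard, K. Madapusi Pera, \emph{Arithmetic of Borcherds products}, Ast\'erisque 421 (2020).
\bibitem{Ic} A. Ichino, \emph{On the regularized Siegel--Weil formula}, J. reine angew. Math. 539 (2001).
\bibitem{Ka} H. Katsurada, \emph{An explicit formula for Siegel series}, Amer. J. Math. 121 (1999).
\bibitem{Ku1} S. Kudla, \emph{Central derivatives of Eisenstein series and height pairings}, Ann. of Math. 146 (1997).
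\bibitem{Ku2} S. Kudla, \emph{Integrals of Borcherds forms}, Compositio Math. 137 (2003).
\bibitem{Ku3} S. Kudla, \emph{Special cycles and derivatives of Eisenstein series}, in: Heegner points and Rankin $L$-series, MSRI Publ. 49, 2004.
\bibitem{KM} S. Kudla, J. Millson, \emph{The theta correspondence and harmonic forms I}, Math. Ann. 274 (1986).
\bibitem{KRa} S. Kudla, S. Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. 140 (1994).
\bibitem{KR} S. Kudla, M. Rapoport, \emph{Arithmetic Hirzebruch--Zagier cycles}, J. reine angew. Math. 515 (1999); arXiv:math/9904083.
\bibitem{KRY} S. Kudla, M. Rapoport, T. Yang, \emph{Modular forms and special cycles on Shimura curves}, Ann. of Math. Studies 161, 2006.
\bibitem{LZ} C. Li, W. Zhang, \emph{On the arithmetic Siegel--Weil formula for GSpin Shimura varieties}, Invent. Math. 228 (2022).
\bibitem{XLi} X. Li, \emph{On the arithmetic Siegel--Weil formula for orthogonal Shimura varieties over a general totally real field}, arXiv:2610.31173.
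\bibitem{Luo} Y. Luo, \emph{Kudla--Rapoport conjecture for unramified maximal parahoric level}, arXiv:2504.18528.
\bibitem{Ma} H. Maass, \emph{Siegel's modular forms and Dirichlet series}, Lecture Notes in Math. 216, 1971.
\bibitem{MP} K. Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup. 52 (2019).
\bibitem{McG} W. McGraw, \emph{The rationality of vector valued modular forms associated with the Weil representation}, Math. Ann. 326 (2003).
\bibitem{Ri} K. Ribet, \emph{Galois representations attached to eigenforms with Nebentypus}, in: Lecture Notes in Math. 601, 1977.
\bibitem{Sc} J. Schofer, \emph{Borcherds forms and generalizations of singular moduli}, J. reine angew. Math. 629 (2009).
\bibitem{Sh} G. Shimura, \emph{Confluent hypergeometric functions on tube domains}, Math. Ann. 260 (1982).
\bibitem{Te} U. Terstiege, \emph{Intersections of arithmetic Hirzebruch--Zagier cycles}, Math. Ann. 349 (2011).
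\bibitem{Vig} M.-F. Vign\'eras, \emph{Facteurs gamma et \'equations fonctionnelles}, in: Lecture Notes in Math. 627, 1977.
\bibitem{Vis} A. Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. 97 (1989).
\bibitem{Wu} C. Wu, \emph{On a critical case of Rallis inner product formula}, arXiv:1603.04123.
\bibitem{Zh} W. Zhang, \emph{Weil representation and arithmetic fundamental lemma}, Ann. of Math. 193 (2021).
\end{thebibliography}
\end{document}
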